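\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{problem}[lem]{Problem}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GSOL}{GSol}
\DeclareMathOperator{\FGSOL}{FGSol}
\newcommand{\dH}{d^{\mathrm H}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}

\begin{document}

\title{Testability of commutator relations between permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
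A system of relations is \emph{testable} if a number of queries independent of $n$ suffices to tell its solutions in $\Sym(n)$ from tuples that are far from all solutions. Becker, Lubotzky and Mosheiff proved testability when the associated group is amenable, and non-testability when it has property $(\tau)$ and infinitely many finite quotients.

We extend both criteria by showing that testability is unaffected by adjoining a relation $[\X,\Y]=w$, where $\X,\Y$ are new variables and $w$ is any word in the old ones. This operation also preserves stability and polynomial stability. In particular, surface groups are stable in permutations in the strict sense, where no points may be added.

The main tool is a local form of Ore's theorem: every even permutation close to $[a,b]$ is the commutator of a pair close to $(a,b)$, with a polynomial bound independent of $n$. Along the way we determine the optimal stability rate of $\mathsf{XY=YX}$.
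\end{abstract}

\maketitle

\section{Introduction}

Suppose that we have oracle access to permutations $A,B,C,D$ of $[n]=\{1,\dotsc,n\}$, and want to know whether
\begin{equation}\label{eq:genus2}
[A,B]=[C,D],\qquad\text{where }[A,B]=ABA^{-1}B^{-1}.
\end{equation}
Can a bounded number of queries distinguish the solutions of \eqref{eq:genus2} from the quadruples that are far from every solution? Problems of this kind were introduced by Becker, Lubotzky and Mosheiff \cite{BLM}, who left this one open. We answer it positively, as a special case of an extension of their main theorems.

Those theorems concern the family $\GSOL_E$ of edge-labelled graphs, finite or infinite, that describe the solutions of a system $E$, and the subfamily $\FGSOL_E$ of finite connected graphs. Let $\iota(G)$ be the infimum of $|\partial U|/|U|$ over finite nonempty vertex sets $U$, where $\partial U$ is the edge boundary. For finite $G$, let $h(G)$ be the same infimum over sets containing at most half of the vertices. By \cite[Theorems 1 and 2]{BLM}, the system $E$ is testable if
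\begin{equation}\label{eq:pos}
\iota(G)=0\text{ for all }G\in\GSOL_E,
\end{equation}
and it is non-testable if
\begin{equation}\label{eq:neg}
\FGSOL_E\text{ is infinite and }\inf\{h(G)\mid G\in\FGSOL_E\}>0.
\end{equation}
Relation \eqref{eq:genus2} satisfies neither condition: taking $C=A$ and $D=B$ gives both a regular tree and long cycles, up to loops and multiple edges. We show that it is enough to check the conditions after removing all relations of a certain form.

\begin{defn}[Handle extension]
Let $E$ be a system of relations over an alphabet $S$. A \emph{handle extension} of $E$ is a system $E\cup\{[\X,\Y]=w\}$ over $S\sqcup\{\X,\Y\}$, where $w$ is a word in the letters of $S$ and their inverses.

Let $E_1,\dotsc,E_k$ be systems, possibly empty, over disjoint alphabets. A system is \emph{assembled from} $E_1,\dotsc,E_k$ if it arises from $E_1\cup\dotsb\cup E_k$ by zero or more successive handle extensions.
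\end{defn}

\begin{thm}[Main theorem]\label{thm:main}
Let $E$ be assembled from $E_1,\dotsc,E_k$. Then $E$ is testable if and only if every $E_i$ is testable. In particular:
\begin{enumerate}
\item If every $E_i$ satisfies \eqref{eq:pos}, then $E$ is testable.
\item If some $E_i$ satisfies \eqref{eq:neg}, then $E$ is non-testable.
\end{enumerate}
\end{thm}

The two criteria of \cite{BLM} are the case of one system and no handle extensions. Relation \eqref{eq:genus2} is assembled from two empty systems on one letter each, so it is testable. In fact it can be tested with polynomially many queries, simply by evaluating it at random points.

\begin{thm}[Stability]\label{thm:stable}
A system assembled from stable systems is stable, and a system assembled from polynomially stable systems is polynomially stable. If the word $w$ does not involve $\X$ or $\Y$, then $\{[\X,\Y]=w\}$ is $O(\eps^{-448})$-stable. In particular, this holds for the surface relation $[s_1,s_2]\dotsm[s_{2g-1},s_{2g}]=1$.
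\end{thm}

Ore \cite{Ore} proved that every even permutation is a commutator. Theorems \ref{thm:main} and \ref{thm:stable} rest on the following local version, in which $\dH$ is the normalized Hamming metric.

\begin{thm}[The commutator map is uniformly open]\label{thm:open}
There is an absolute constant $C$ with the following property. For all $a,b\in\Sym(n)$ and every even $\sigma\in\Sym(n)$, there are $a',b'\in\Sym(n)$ such that $[a',b']=\sigma$ and
\[
\dH(a,a')+\dH(b,b')\le C\,\dH([a,b],\sigma)^{1/448}.
\]
\end{thm}

We do not expect the exponent $1/448$ to be optimal. When $\sigma$ is the identity we obtain the optimal bound.

\begin{thm}[Optimal rate for commutation]\label{thm:commute}
There is an absolute constant $C$ such that for all $a,b\in\Sym(n)$ there are commuting $a',b'\in\Sym(n)$ with
\[
\dH(a,a')+\dH(b,b')\le C\,\dH(ab,ba)^{1/2}.
\]
\end{thm}

\subsection{The framework}

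We use the model of \cite{BLM}. A \emph{system of relations} over a finite alphabet $S$ is a finite set $E$ of equations $w_1=w_2$ between elements of the free group $F_S$. For a tuple $\rho\in\Sym(n)^S$ and $w\in F_S$, let $w(\rho)$ be the permutation obtained by substitution. For permutations $f,g$ of an $n$-element set, put
\[
\Delta(f,g)=|\{x\mid fx\ne gx\}|,\qquad \dH(f,g)=\Delta(f,g)/n.
\]
Both metrics are bi-invariant. The distance $\dH$ between tuples is the sum over the coordinates, so $\dH(w(\rho),w(\tau))\le|w|\,\dH(\rho,\tau)$.

The \emph{defect} of $\rho$ is the sum of $\dH(w_1(\rho),w_2(\rho))$ over the relations of $E$. A \emph{solution} is a tuple of defect $0$. A tuple is \emph{$\eps$-far} if it has distance at least $\eps$ from all solutions on the same set.

\begin{defn}[Testability and stability]
The system $E$ is \emph{testable} if for each $\eps>0$ some randomized algorithm accepts solutions and rejects $\eps$-far tuples, each with probability at least $0.99$, while reading a number of entries of the permutations and their inverses that is bounded independently of $n$.

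It is \emph{stable} if every tuple of defect $\delta$ is within $F(\delta)$ of a solution, for a nondecreasing function $F$, independent of $n$, with $F(\delta)\to0$ as $\delta\to0$. If $F(\delta)=O(\delta^{1/D})$, then $E$ is \emph{$O(\eps^{-D})$-stable}, or \emph{polynomially stable}. In this case, checking the relations at $O(\eps^{-D})$ random points is a tester.
\end{defn}

For a finite set $W\subset F_S$, the \emph{$W$-statistics} $N_{\rho,W}$ of $\rho$ is the distribution of $\{w\in W\mid w(\rho)x=x\}$ for a uniformly random point $x$. Note that $\dTV(N_{\rho,W},N_{\tau,W})=O_W(\dH(\rho,\tau))$, where $\dTV$ is the total-variation distance.

\begin{fact}[{\cite[Theorem 3]{BLM}}]\label{fact:stat}
The system $E$ is testable if and only if for every $\eps>0$ there are a finite $W\subset F_S$ and $\delta>0$ such that $\dTV(N_{\rho,W},N_{\tau,W})\ge\delta$ whenever $\rho$ is a solution and $\tau$ is an $\eps$-far tuple on the same set.
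\end{fact}

We also need a classical fact, usually attributed to Gleason.

\begin{fact}[see \cite{Bertram}]\label{fact:cycles}
Every even permutation of an $n$-element set equals $yz^{-1}$ for some $n$-cycles $y,z$. Since $y$ and $z$ are conjugate, it is a commutator.
\end{fact}

Let $f$ be a permutation of a finite set $\Omega$. An \emph{$f$-arc} of length $\ell\ge1$ is a sequence of distinct points $x,fx,\dotsc,f^{\ell-1}x$, often regarded as a set. For $U\subset\Omega$, the \emph{first-return map} $f_U\in\Sym(U)$ sends $x$ to the first of $fx,f^2x,\dotsc$ that lies in $U$. Its cycles correspond to the cycles of $f$ that meet $U$. If $u$ is a permutation supported on $U$, then
\begin{equation}\label{eq:return}
(fu)_U=f_Uu.
\end{equation}
Fixed points always count as cycles.

\subsection{Overview}

Section \ref{sec:survey} compares our results with earlier work and lists what remains open. Section \ref{sec:groups} states consequences for groups. Theorem \ref{thm:commute} is proved in Section \ref{sec:commute} and is used in the proof of Theorem \ref{thm:open} in Section \ref{sec:open}. In these two sections all implied constants are absolute. Section \ref{sec:main} deduces Theorems \ref{thm:main} and \ref{thm:stable}.

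\section{Previous work and further questions}\label{sec:survey}

\subsection{Previous work}

The study of stability in permutations began with Glebsky and Rivera \cite{GR}. Arzhantseva and P\u{a}unescu \cite{AP} proved that $\mathsf{XY=YX}$ is stable. Becker and Mosheiff proved that it is $O(\eps^{-D})$-stable for some $D$, and that necessarily $D\ge2$ \cite[Theorems 1.16 and 1.17]{BM}. The least such $D$ is asked for in \cite[Section 2.2]{BLM}. By Theorem \ref{thm:commute}, it is $2$.

The positive criterion of \cite{BLM} covers the systems that present amenable groups. The sequel \cite{BLM2} extends it to groups whose largest residually finite quotient is amenable. Further non-amenable examples come from the stability of virtually free groups \cite{LL} and of certain amalgams over finite subgroups \cite{AP2,GS}. None of these results applies to hyperbolic surface groups.

The closest earlier result is due to Lazarovich, Levit and Minsky \cite{LLM}. They proved that orientable hyperbolic surface groups are \emph{flexibly} stable: an approximate solution is close to a solution on a slightly larger set. Their proof cuts a branched cover into pieces and completes the pieces by adding area. Whether the extra points can be avoided is recorded as open in \cite{LLM,LL,Bradford}, and the weaker question of testability is recorded in \cite[Section 2.2]{BLM}. The difference matters, since the negative results of \cite{BL,BLM} are proved by deleting a single point from a solution. Our proof also cuts and completes, but it is combinatorial and does not use the results of \cite{LLM}. It finds the points needed for the completion inside the given set.

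\subsection{Further questions}

Theorem \ref{thm:main} is not a characterization of all testable systems. Our method needs a handle, so it does not cover hyperbolic triangle groups, for example. We also have not determined the optimal rates, apart from Theorem \ref{thm:commute}.

\begin{problem}
Does Theorem \ref{thm:open} hold with exponent $1/2$? By \cite[Theorem 1.17]{BM}, no larger exponent is possible.
\end{problem}

\begin{problem}
The flexible correction in \cite{LLM} has size $O(\delta\log(1/\delta))$ for defect $\delta$. Does this bound hold in the strict model in genus at least $2$?
\end{problem}

\section{Consequences in group theory}\label{sec:groups}

Write $\Gamma(E)=\langle S\mid E\rangle$. Testability, stability and polynomial stability of $E$ depend only on this group, by \cite{BLM}, \cite{AP} and \cite{BM} respectively, so we apply the terms to finitely presented groups. Condition \eqref{eq:pos} says that $\Gamma(E)$ is amenable. Condition \eqref{eq:neg} says that it has property $(\tau)$ and infinitely many finite quotients.

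A union of systems over disjoint alphabets presents a free product. Now glue an orientable surface of genus $g\ge1$ with $k\ge1$ boundary circles to a connected complex, along loops $w_1,\dotsc,w_k$. The fundamental group acquires generators $x_i,y_i,t_j$ and one relation
\[
[x_1,y_1]\dotsm[x_g,y_g]=w_1\,(t_2w_2t_2^{-1})\dotsm(t_kw_kt_k^{-1}).
\]
We call this \emph{attaching a surface of positive genus}. It amounts to taking a free product with copies of $\ZZ$ and then making one handle extension. Theorems \ref{thm:main} and \ref{thm:stable} therefore give the following.

\begin{cor}[Main theorem in group terms]
Let $\Gamma$ be obtained from a free product $\Gamma_1*\dotsb*\Gamma_k$ of finitely presented groups by successively attaching finitely many surfaces of positive genus. Then $\Gamma$ is testable if and only if all $\Gamma_i$ are. In particular, $\Gamma$ is testable if all $\Gamma_i$ are amenable. If all $\Gamma_i$ are stable, or polynomially stable, then so is $\Gamma$.
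\end{cor}

\begin{cor}
The fundamental group of every closed surface is stable in permutations. Every cocompact Fuchsian group whose quotient surface has positive genus is polynomially stable.
\end{cor}

\begin{proof}
Theorem \ref{thm:stable} covers orientable surfaces of positive genus. It also covers non-orientable surfaces of genus $g\ge3$, whose groups are presented by $[x,y]=z_1^2\dotsm z_{g-2}^2$. The remaining surface groups are polycyclic, hence stable by \cite[Theorem 1.2]{BLT}.

The Fuchsian groups in question are presented by systems assembled from empty systems and systems $\{z^m=1\}$. The latter are $O(\eps^{-1})$-stable: replace each cycle whose length does not divide $m$ by fixed points.
\end{proof}

\section{Proof of Theorem \ref{thm:commute}}\label{sec:commute}

Away from the points where $a$ and $b$ fail to commute, their graph locally looks like a quotient of the square grid. We first remove the thin cylinders from this graph. We then cut the rest into rectangles, using the return map of $a$ to a few $b$-arcs, and close each rectangle into a torus. The second step is a discrete form of the familiar decomposition of a translation surface into rectangles over a transversal.

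Fix an integer $r\ge4$. Let $a,b$ be permutations of an $n$-element set $\Omega$, and suppose that $D=\{x\mid abx\ne bax\}$ has at most $m$ points. We prove by induction on $n$ that $a$ and $b$ can be made to commute by changing at most
\begin{equation}\label{eq:goal}
246\,(mr+n/r)
\end{equation}
entries. Theorem \ref{thm:commute} follows by taking $m=|D|\ge1$ and $r=4\lceil\sqrt{n/m}\rceil$.

Put $R=20r$. Let $\|\cdot\|$ be the maximum norm on $\ZZ^2$, let $e_1,e_2$ be the standard basis, and call $\{z\in\ZZ^2\mid\|z\|\le R\}$ \emph{the box}. For $y\in\Omega$, define $\chi_y(i,j)=b^ja^iy$ on the box. Call $y$ \emph{regular} if the image of $\chi_y$ avoids $D$. For regular $y$, induction on $|j|$ gives
\begin{equation}\label{eq:chart}
\chi_y(z+e_1)=a\chi_y(z),\qquad\chi_y(z+e_2)=b\chi_y(z)
\end{equation}
whenever the arguments lie in the box. Following a monotone lattice path from $0$ to $u$, we deduce that
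\begin{equation}\label{eq:translate}
\chi_y(z)=\chi_y(z')\implies\chi_y(z+u)=\chi_y(z'+u)
\end{equation}
whenever all four arguments lie in the box.

\subsection{Removing a thin cylinder}

Suppose first that $\chi=\chi_y$ is not injective on $[0,r)^2$ for some regular $y$. Choose a nonzero $v=(v_1,v_2)$ of least norm with $\chi(v)=\chi(0)$. By \eqref{eq:translate}, $\|v\|<r$ and $\chi(-v)=\chi(0)$. We use only \eqref{eq:chart} and the fact that $\chi$ avoids $D$, so by symmetry we may assume that $|v_1|\le v_2$.

On the cylinder $Y=\ZZ^2/\ZZ v$, define the height $H(z)=z_1-v_1z_2/v_2$. A step by $e_1$ or $e_2$ changes the height by at most $1$. Each half-open unit interval of heights contains exactly $v_2$ points of $Y$. Each point has a \emph{standard representative} with $0\le z_2<v_2$, and this has norm at most $|H(z)|+r$. By \eqref{eq:translate}, representatives of the same point that lie in the box have the same image under $\chi$. So $\chi$ is well defined, and satisfies \eqref{eq:chart}, on the band $\{|H|\le10r\}\subset Y$.

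\emph{Case 1: $\chi$ is not injective on $\{|H|\le2r\}$.} Let $d$ be the difference of the standard representatives of two distinct points with the same image. Then $\|d\|\le6r$, $|d_2|<v_2$ and $\chi(d)=\chi(0)$. If $H(d)=0$ then $0<\|d\|<\|v\|$, which is impossible. So we may assume that $0<H(d)\le4r$. By \eqref{eq:translate}, $\chi$ is invariant under translation by $\pm d$ within the band $\{|H|\le10r\}$. Hence the image of $\{0\le H<H(d)\}$ is invariant under $a$ and $b$. This image is nonempty and avoids $D$, so we apply the induction hypothesis to its complement.

\emph{Case 2: $\chi$ is injective on $\{|H|\le2r\}$.} Identify this band with its image, and let $A=\{0\le H<r\}$, so that $|A|=rv_2$. Identify $A$ with the torus $Y/\ZZ re_1$. Identify $Y\setminus A$ with $Y$ by translating the part $\{H\ge r\}$ by $-re_1$. The steps by $e_1$ and $e_2$ in these two models define new commuting permutations of $Y$ that preserve $A$. They differ from the old steps in at most $4v_2$ entries, all at points with height in $[-1,r+1)$.

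Make the same changes to $a$ and $b$. The new permutations commute at all points with height in $[-2,r+2)$, because the computation takes place inside $\{|H|\le2r\}$. At any other point, neither $ab$ nor $ba$ uses a changed entry. Thus we have split off a commuting pair on $A$, at a cost of at most $4|A|/r$ entries, without enlarging $D$. The induction hypothesis for $\Omega\setminus A$ gives \eqref{eq:goal}.

\subsection{Cutting into rectangles}

Suppose now that $\chi_y$ is injective on $[0,r)^2$ for every regular $y$. Let $N$ be a maximal set of regular points whose squares $\chi_y([0,r)^2)$ are pairwise disjoint. Then $|D\cup N|\le\mu$, where $\mu=m+n/r^2$. Put
\[
T=\{b^jx\mid x\in D\cup N,\ |j|\le R\}.
\]

Every $y\in\Omega$ satisfies $a^iy\in T$ for some $|i|\le R$. If $y$ is not regular, this holds by definition. If $y$ is regular, then $\chi_y(i,j)=\chi_{y'}(i',j')$ for some $y'\in N$ and $i,j,i',j'\in[0,r)$. By \eqref{eq:chart} for $y'$, we get $a^{i-i'}y=b^{j'-j}y'\in T$.

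It follows that the return time $\ell(x)$ of $x\in T$ to $T$ under $a$ is at most $2R+1$, and that the \emph{rows} $\{a^ix\mid0\le i<\ell(x)\}$, $x\in T$, partition $\Omega$.

Let $B$ be the set of points $x$ such that exactly one of $x,bx$ lies in $T$. Since $T$ is a union of at most $\mu$ $b$-arcs, $|B|\le2\mu$. Call $x\in T$ \emph{good} if $x\notin D$ and $a^ix\notin B$ for $0\le i\le\ell(x)$. At most $|D|+2|B|\le5\mu$ points of $T$ are not good.

The row of a good point $x$ avoids $D$, because $D\subset T$. Hence $ba^ix=a^ibx$ for $0\le i\le\ell(x)$, and this point lies in $T$ exactly when $a^ix$ does. So $bx\in T$ and $\ell(bx)=\ell(x)$. The restriction of $b$ to the good points therefore extends to a permutation $\beta$ of $T$ that preserves $\ell$.

Let $a'$ rotate each row cyclically, and let $b'(a^ix)=a^i\beta x$ for $x\in T$ and $0\le i<\ell(x)$. These permutations commute, and
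\[
\Delta(a,a')+\Delta(b,b')\le|T|+5\mu(2R+1)\le6\mu(2R+1)\le246\mu r.
\]
This proves \eqref{eq:goal}, and with it Theorem \ref{thm:commute}.\qed

\section{Proof of Theorem \ref{thm:open}}\label{sec:open}

Write $\Omega=[n]$ and $\omega=\sigma^{-1}$. The equation $[a,b]=\sigma$ is equivalent to $bab^{-1}=\omega a$, and
\[
\Delta([a,b],\sigma)=\Delta(bab^{-1},\omega a).
\]
So $b$ is an approximate isomorphism between the cycles of $a$ and those of $c=\omega a$, and we want to make it exact. The difficulty is that every change to $a$ also changes $c$.

Here is a sketch. We set aside a small union $P$ of $a$-arcs, together with its image $bP$. An entry of $a$ at a point of $P\cap bP$ can be changed without harming the parts of $a$ and $c$ that we wish to keep. If many such points are moved by $\omega$, they let us reroute $a$ and $c$ independently near a sparse set of cuts, and so repair all the errors. Fact \ref{fact:cycles} then joins the unused points into one cycle on each side. This is Proposition \ref{prop:repair}. A suitable set $P$ is constructed in Proposition \ref{prop:spare}, unless $\omega$ moves few points, in which case Theorem \ref{thm:commute} applies.

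\subsection{Completing a partial permutation}

A \emph{partial permutation} $\alpha$ of $\Omega$ is an injection from a subset of $\Omega$ into $\Omega$. Its edges $x\to\alpha x$ form disjoint paths and cycles.

\begin{lem}\label{lem:complete}
Let $\omega$ be even, and let $\alpha$ be a partial permutation such that $\alpha$ and $\omega\alpha$ have the same number of cycles. Then $\alpha$ extends to $a'\in\Sym(\Omega)$ such that $a'$ has at most one cycle besides those of $\alpha$, and $\omega a'$ has at most one cycle besides those of $\omega\alpha$.
\end{lem}

\begin{proof}
Let $U$ be the set where $\alpha$ is undefined. We may assume that $U\ne\emptyset$. Extend $\alpha$ arbitrarily to a permutation $f$, and let $g=\omega f$. The cycles of $f$ and $g$ that avoid $U$ are the cycles of $\alpha$ and $\omega\alpha$, respectively.

Since $f$ and $g$ have the same sign, their numbers of cycles have the same parity. By the hypothesis, the same is true of $f_U$ and $g_U$. So $g_Uf_U^{-1}$ is even, and by Fact \ref{fact:cycles} it equals $yz^{-1}$ for $|U|$-cycles $y,z\in\Sym(U)$. Put $u=f_U^{-1}z$ and $a'=fu$. By \eqref{eq:return}, $a'_U=z$ and $(\omega a')_U=y$.
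\end{proof}

\subsection{Choosing the cuts}

The next lemma enlarges a set of cuts so that no cut is isolated along either of two permutations. Its proof uses the standard random construction of dominating sets \cite[Chapter 1]{AS}.

\begin{lem}\label{lem:cuts}
Let $a,c\in\Sym(\Omega)$, let $K_0\subset\Omega$, and let $t\ge32$ be an integer. There is a set $K\supset K_0$ with $|K|\le9|K_0|+272n/t^3$ such that
\begin{equation}\label{eq:partner}
\text{for all $x\in K$ and $f\in\{a,c\}$, there is $j$ with $2\le|j|\le2t^2$ and $f^jx\in K$.}
\end{equation}
\end{lem}

\begin{proof}
For $f=a$ and for $f=c$, partition each $f$-cycle of length at least $t^2$ into $f$-arcs with lengths in $[t^2,2t^2)$. This gives \emph{blocks} of two kinds, at most $2n/t^2$ in total. Call a block $I$ \emph{easy} if it has four points that lie in no block of the other kind, or four points that lie in a single block of the other kind. In this case let $K_I$ consist of four such points. A block that is not easy meets at least $(t^2-3)/3\ge t^2/4$ blocks of the other kind.

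Select each block independently with probability $32/t$. For a block that is not easy, the number of selected blocks of the other kind that meet it is binomial with mean at least $8t$. By Chebyshev's inequality, this number is less than $4$ with probability at most $1/(2t)$. Whenever this happens, select in addition four blocks of the other kind that meet it. The expected number of selected blocks is at most $(34/t)(2n/t^2)$. Fix an outcome with at most $68n/t^3$ of them. For each block $I$ that is not easy, let $K_I$ consist of four points of $I$ that lie in selected blocks of the other kind.

Let $K$ be the union of $K_0$ and the sets $K_I$ for all blocks $I$ that are selected or meet $K_0$. The bound on $|K|$ follows.

Every block $I'$ that meets $K$ contains at least four points of $K$. This is clear if $I'$ is selected or meets $K_0$. Otherwise $I'$ meets one of the sets $K_I\subset K$, with $I$ of the other kind. As $I'$ is not selected, $I$ must be easy with $K_I\subset I'$.

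Among four points of an arc, each is at distance at least $2$ from one of the others. This proves \eqref{eq:partner} when $x$ lies in an $f$-block. Otherwise $x$ lies on an $f$-cycle of length $\ell<t^2$, and we take $j=2\ell$.
\end{proof}

\subsection{Repair using spare points}

For $p\in\Omega$, write $T(p)=\{\omega^{-1}p,p,\omega p\}$.

\begin{defn}[Spare point]
Let $a,b\in\Sym(\Omega)$ and $P\subset\Omega$. A point $p$ is \emph{spare} for $(a,b,P)$ if $\omega p\ne p$ and $T(p)\cup a^{-1}T(p)\subset P\cap bP$.
\end{defn}

\begin{prop}\label{prop:repair}
There is an absolute constant $C_0$ for which the following holds. Let $\omega$ be even and let $t\ge32$ be an integer. Suppose that $\Delta(bab^{-1},\omega a)\le n/t^3$, that $P$ is a union of at most $n/t^3$ $a$-arcs, and that at least $C_0n/t$ points are spare for $(a,b,P)$. Then there are $a',b'\in\Sym(\Omega)$ with $b'a'b'^{-1}=\omega a'$ and
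\[
\Delta(a,a')+\Delta(b,b')\le2|P|+O(n/t).
\]
\end{prop}

\begin{proof}
Put $c=\omega a$ and $Q=bP$. Let $a^*=a_{\Omega\setminus P}$, and let $c^*=ba^*b^{-1}$, a permutation of $\Omega\setminus Q$. We construct a partial permutation $\alpha$ whose cycles form a copy of $a^*$, while the cycles of $\omega\alpha$ form a copy of $c^*$. In the first two steps, $(f,G,f^*)$ stands for either of the triples $(a,P,a^*)$ and $(c,Q,c^*)$.

\medskip\noindent\emph{Step 1: The cuts.}
Call $x$ \emph{exceptional} for $(f,G,f^*)$ if either $x\notin G$ and $f^*x\ne fx$, or $x\in G$ and $fx\notin G$. Form $K_0$ by taking, for each of the two triples, the points $f^{-1}x,x,fx$ for every exceptional $x$, and one point from every $f$-cycle contained in $G$.

For $(a,P,a^*)$ there are at most $2n/t^3$ exceptional points and at most $n/t^3$ such cycles. The same bounds hold for the conjugate triple $(bab^{-1},Q,c^*)$. Replacing $bab^{-1}$ by $c$ increases each count by at most $n/t^3$. Hence Lemma \ref{lem:cuts} gives a set $K\supset K_0$ that satisfies \eqref{eq:partner} and $|K|=O(n/t^3)$.

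\medskip\noindent\emph{Step 2: The points to be replaced.}
An \emph{$f$-piece} is an arc $fx,\dotsc,f^\ell x$, where $x\in K$ and $\ell\ge1$ is least with $f^\ell x\in K$. The $f$-pieces partition the $f$-cycles that meet $K$. Call a piece \emph{short} if $\ell\le2t^2$. Let $Z_f$ be the set of points outside $G$ that lie in short $f$-pieces. Then $|Z_f|\le2t^2|K|=O(n/t)$. We claim that for every $x\notin G$:
\begin{enumerate}[label=(\roman*)]
\item If $f^*x\ne fx$, then both $x$ and $f^*x$ lie in $Z_f$.
\item If neither $x$ nor $f^*x$ lies in $Z_f$, then $x\notin K$.
\item If exactly one of $x,f^*x$ lies in $Z_f$, then $x\in K$.
\item If $x\in Z_f$, then at least one of $f^*x,(f^*)^{-1}x$ lies in $Z_f$.
\end{enumerate}
In (i), both $x$ and $f^{-1}f^*x$ are exceptional, so $\{x\}$ and $\{f^*x\}$ are pieces. In (ii) and (iii) we have $f^*x=fx$, by (i). If $x\in K$, then \eqref{eq:partner} shows that the piece ending at $x$ or the piece starting at $fx$ is short, which proves (ii). If $x\notin K$, then $x$ and $fx$ lie in the same piece or both lie in no piece, which proves (iii). If (iv) fails, then (i) and (iii) show that $f^{-1}x,x\in K$, and that neither the piece ending at $f^{-1}x$ nor the piece starting at $fx$ is short. This contradicts \eqref{eq:partner} at $x$.

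Call $z\in Z_f$ \emph{initial} if $(f^*)^{-1}z\notin Z_f$, \emph{final} if $f^*z\notin Z_f$, and \emph{inner} if it is neither. By (iv), no point is both initial and final. By (i) and (iii), a final point lies in $K$, and an initial point has the form $fx=f^*x$ with $x\in K$.

\medskip\noindent\emph{Step 3: The replacements.}
At most $6|K|$ points $p$ have $T(p)\cup a^{-1}T(p)$ meeting $K$. Each set $T(p)$ meets $T(p')$ for at most five points $p'$. Since $|K|+|Z_a|+|Z_c|=O(n/t)$, for large enough $C_0$ we can greedily choose spare points
\[
p_x,\ r_x\quad(x\in K),\qquad v_z\quad(z\in Z_a),\qquad v'_z\quad(z\in Z_c)
\]
with two properties. Their sets $T(\cdot)$ are pairwise disjoint, and if $T$ is the union of these sets, then $J=T\cup a^{-1}T$ is disjoint from $K$. Note that $J\subset P\cap Q$.

Define $\varphi\colon\Omega\setminus P\to\Omega$ and $\psi\colon\Omega\setminus Q\to\Omega$ by
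\[
\varphi(z)=\begin{cases}
z& z\notin Z_a,\\
p_x& z=ax\text{ is initial in }Z_a,\\
r_z& z\text{ is final in }Z_a,\\
v_z& z\text{ is inner in }Z_a,
\end{cases}
\qquad
\psi(z)=\begin{cases}
z& z\notin Z_c,\\
\omega p_x& z=cx\text{ is initial in }Z_c,\\
r_z& z\text{ is final in }Z_c,\\
v'_z& z\text{ is inner in }Z_c.
\end{cases}
\]
Both maps are injective, since $T\subset P\cap Q$. Define $\alpha$ by the following rules.
\begin{enumerate}[label=(R\arabic*)]
\item $\alpha x=ax$ for $x\notin K\cup J$.
\item $\alpha x=p_x$ and $\alpha r_x=ax$ for $x\in K$.
\item $\alpha\varphi(z)=\varphi(a^*z)$ whenever $z,a^*z\in Z_a$.
\item $\alpha\psi(z)=\omega^{-1}\psi(c^*z)$ whenever $z,c^*z\in Z_c$.
\end{enumerate}
The points $x$ and $ax$ in (R1) and (R2) lie outside $T$. An edge of type (R3) starts at some $p_x$ or $v_z$, and ends at some $r_x$ or $v_z$. An edge of type (R4) starts at some $\omega p_x$ or $v'_z$, and ends at some $\omega^{-1}r_x$ or $\omega^{-1}v'_z$. Since $\omega$ moves every spare point, no two edges share a starting point or an endpoint. So $\alpha$ is a partial permutation, and
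\begin{equation}\label{eq:dead}
\alpha\text{ is undefined at all the points }\omega^{\pm1}r_x,\ \omega^{\pm1}v_z,\ \omega^{\pm1}v'_z.
\end{equation}

\medskip\noindent\emph{Step 4: The cycles of $\alpha$ and $\omega\alpha$.}
We first check that
\begin{equation}\label{eq:copies}
\alpha\varphi=\varphi a^*\qquad\text{and}\qquad(\omega\alpha)\psi=\psi c^*.
\end{equation}
Let $x\notin P$. If both $x$ and $a^*x$ lie in $Z_a$, the first identity at $x$ is (R3). If exactly one of them does, it follows from (i), (iii) and (R2). If neither does, it follows from (i), (ii) and (R1), since $J\subset P$. The second identity is checked in the same way, using (R4) and $J\subset Q$. Here (R1) gives $\omega\alpha x=cx$, while (R2) gives $\omega\alpha x=\omega p_x$ and $\omega\alpha r_x=cx$.

Thus the image of $\varphi$ is a union of cycles of $\alpha$, and the image of $\psi$ is a union of cycles of $\omega\alpha$. We claim that there are no other cycles.

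Suppose that $O$ is another cycle of $\alpha$. It has no edge of type (R3), as these lie in the image of $\varphi$. By \eqref{eq:dead}, it has no edge of type (R4). Any edge leaving $p_x$ or entering $r_x$ is of type (R3), so $O$ has no edge of type (R2) either. Hence $O$ is an $a$-cycle that avoids $K$, and so it avoids $Z_a$. Since $O$ is disjoint from the image of $\varphi$, it lies in $P$. But every $a$-cycle in $P$ meets $K_0$, a contradiction.

The argument for $\omega\alpha$ is parallel. Its edges of type (R4) lie in the image of $\psi$. Its edges of type (R3) end at points $\omega r_x$ or $\omega v_z$, so by \eqref{eq:dead} they lie on no cycle. Any of its edges leaving $\omega p_x$ or entering $r_x$ is of type (R4). So another cycle would be a $c$-cycle in $Q$ that avoids $K$, which is again impossible.

\medskip\noindent\emph{Step 5: Completion.}
Since $a^*$ and $c^*$ have the same number of cycles, Lemma \ref{lem:complete} applies to $\alpha$ and gives a permutation $a'$. The complement of the image of $\varphi$ is a single cycle of $a'$, of length $|P|$. The complement of the image of $\psi$ is a single cycle of $\omega a'$, of length $|Q|=|P|$.

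Define $b'=\psi b\varphi^{-1}$ on the image of $\varphi$, and extend it by any isomorphism between these two cycles. By \eqref{eq:copies}, $b'a'b'^{-1}=\omega a'$. Finally, $a'=a$ outside $K\cup P$, and $b'=b$ outside $P\cup Z_a\cup b^{-1}Z_c$.
\end{proof}

\subsection{Producing spare points}

We shall take $P$ to be a random union of arcs, using the following lemma.

\begin{lem}\label{lem:sample}
Let $\mathcal B$ be a family of disjoint subsets of $\Omega$, each of size at most $k$. Let $A_1,\dotsc,A_N$, with $N\le n$, be subsets of $\bigcup\mathcal B$, each of size at most $j$. For every $q\ge1$, some subfamily of $\mathcal B$ has a union of size at most $2n/q$ that contains $A_i$ for at least $q^{-j}N-kq$ indices $i$.
\end{lem}

\begin{proof}
Take each member of $\mathcal B$ independently with probability $1/q$. The expected number of indices $i$ with $A_i$ in the union is at least $q^{-j}N$. The size of the union has mean at most $n/q$ and variance at most $kn/q$, so it exceeds $2n/q$ with probability at most $kq/n$. Those outcomes contribute at most $kq$ to the expectation.
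\end{proof}

If $a$ has many short cycles, a random union of $a$-arcs consists of too many arcs. We therefore first lengthen some cycles of $a$, by multiplying it by a permutation that almost commutes with $b$.

\begin{prop}\label{prop:spare}
Let $q$ be a sufficiently large integer, let $k=q^{64}$, and suppose that $n\ge k^7$ and that $\omega$ moves at least $n/q^2$ points. For all $a,b\in\Sym(\Omega)$ there are $a_1\in\Sym(\Omega)$ and $P\subset\Omega$ such that:
\begin{enumerate}
\item $\Delta(a,a_1)\le2n/q$ and $\Delta(ba_1b^{-1},\omega a_1)\le\Delta(bab^{-1},\omega a)+2n/k$.
\item $|P|\le2n/q$, and $P$ is a union of at most $7n/k$ $a_1$-arcs.
\item At least $n/(8q^{20})$ points are spare for $(a_1,b,P)$.
\end{enumerate}
\end{prop}

\begin{proof}
Partition $\Omega$ into $b$-arcs of length at most $k$, called \emph{segments}, as follows. A $b$-cycle of length at most $k$ is a single \emph{closed} segment, with an arbitrary first point. A $b$-cycle of length $\ell>k$ is split into $\lceil\ell/k\rceil$ \emph{open} segments. There are at most $2n/k$ open segments. Let $V$ be the set of their first points. The \emph{type} of a segment records its length and whether it is open, so there are at most $2k$ types.

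At least $n/q^2-6|V|\ge n/(2q^2)$ points $p$ are moved by $\omega$ and have $T(p)\cup a^{-1}T(p)$ disjoint from $V$. Apply Lemma \ref{lem:sample} to these sets, with $j=6$. We obtain a union $B$ of segments, with $|B|\le2n/q$, such that at least $n/(4q^8)$ points $p$ satisfy
\begin{equation}\label{eq:candidate}
\omega p\ne p\qquad\text{and}\qquad T(p)\cup a^{-1}T(p)\subset B\setminus V.
\end{equation}

For each type, independently, permute the segments of that type in $B$ uniformly at random. Let $u\in\Sym(\Omega)$ send the $i$-th point of each such segment to the $i$-th point of its image, and fix all points outside $B$. Then $u$ preserves $B\setminus V$, and $ubx=bux$ unless $x$ is the last point of an open segment. So $\Delta(bub^{-1},u)\le2n/k$, and $a_1=au$ satisfies (1).

We claim that, for some choice of $u$, at most $6n/k$ cycles of $a_1$ meet $B$. By \eqref{eq:return}, we must count the cycles of $a_Bu$. Call a segment in $B$ \emph{rare} if $B$ contains fewer than $2k^4$ segments of its type. Rare segments contain at most $4k^6\le4n/k$ points in total.

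Fix $x_0\in B$ and follow its orbit $x_{i+1}=a_Bux_i$, revealing $u$ one segment at a time. Suppose that $i<k$ and that $x_0,\dotsc,x_i$ lie in distinct segments, none of them rare. Given what has been revealed, $ux_i$ is uniform on a set of at least $2k^4-k\ge k^4$ points, and hence so is $x_{i+1}$. The segments of $x_0,\dotsc,x_i$ contain at most $k^2$ points, so $x_{i+1}$ falls in one of them with probability at most $k^{-2}$.

Summing over $i<k$, we see that with probability at least $1-1/k$ the cycle of $x_0$ meets a rare segment or has more than $k$ points. At most $4n/k$ cycles meet rare segments, at most $n/k$ cycles have more than $k$ points, and the expected number of points on all other cycles is at most $n/k$. This proves the claim. Fix such a $u$.

Split the cycles of $a_1$ that meet $B$ into at most $7n/k$ arcs of length at most $k$. For $p$ as in \eqref{eq:candidate}, put
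\[
U_p=T(p)\cup a_1^{-1}T(p)=T(p)\cup u^{-1}a^{-1}T(p).
\]
Then $U_p\subset B\setminus V$, so $U_p\cup b^{-1}U_p$ is a subset of $B$ with at most $12$ points. Apply Lemma \ref{lem:sample} to these sets and the family of $a_1$-arcs. It gives a set $P$ satisfying (2) that contains $U_p\cup b^{-1}U_p$ for at least $n/(4q^{20})-kq\ge n/(8q^{20})$ of the points $p$. These points are spare for $(a_1,b,P)$.
\end{proof}

\subsection{Conclusion of the proof}

Let $m=\Delta([a,b],\sigma)$. We may assume that $m\ge1$. Put
\[
q=\lfloor(n/m)^{1/448}\rfloor,\qquad k=q^{64},\qquad t=q^{21}.
\]
We must solve $[a',b']=\sigma$ by changing $O(n/q)$ entries. If $q$ is below an absolute constant, any solution given by Fact \ref{fact:cycles} will do. So assume that $q$ is large. We have $m\le n/k^7$, and in particular $n\ge k^7$. Let $s$ be the number of points moved by $\sigma$.

Suppose that $s\ge n/q^2$. Take $a_1$ and $P$ from Proposition \ref{prop:spare}. Both $m+2n/k$ and $7n/k$ are at most $qn/k=n/t^3$, and $n/(8q^{20})\ge C_0n/t$. So Proposition \ref{prop:repair} applies to $(a_1,b,P)$. The two propositions together change $O(n/q)$ entries.

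Suppose that $s<n/q^2$, and let $U$ be the set of fixed points of $\sigma$. Each of $a_U,b_U$ differs from the original permutation at no more than $s$ points of $U$. Since $\Delta(ab,ba)\le m+s$, they commute at all but $O(n/q^2)$ points. By Theorem \ref{thm:commute}, changing $O(n/q)$ entries gives a commuting pair on $U$. On the remaining $s$ points, use Fact \ref{fact:cycles} to write $\sigma$ as a commutator. The two pairs together form the required $(a',b')$.\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:stable}}\label{sec:main}

For a union of systems over disjoint alphabets, both the defect and the distance to the solutions are sums over the parts. Hence such unions preserve stability and polynomial stability. The union is also testable if and only if every part is. In one direction, run a tester for each of the $k$ parts with parameter $\eps/k$, after reducing its error probability by repetition. In the other, assign the identity to all letters of the other parts.

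It remains to treat one handle extension. Fix a system $E$ over $S$ and a word $w\in F_S$, and let $E'=E\cup\{[\X,\Y]=w\}$. We write tuples for $E'$ as $(\rho,a,b)$, with $\rho\in\Sym(n)^S$. Call a solution $\rho'$ of $E$ \emph{even} if $w(\rho')$ is even. By Theorem \ref{thm:open}, if $\rho$ is within $\eta$ of an even solution, then $(\rho,a,b)$ is within
\begin{equation}\label{eq:correct}
\eta+C\bigl(\dH([a,b],w(\rho))+|w|\eta\bigr)^{1/448}
\end{equation}
of a solution of $E'$.

If $E$ has a solution that is not even, fix one, on $j$ points say. Otherwise put $j=0$. In both cases,
\begin{equation}\label{eq:parity}
\text{every solution of $E$ on $[n-j]$ extends to an even solution on $[n]$.}
\end{equation}
Indeed, on the last $j$ points we can use either the fixed solution or the identity tuple. For $\rho\in\Sym(n)^S$, let $\rho^-$ be the tuple of first-return maps to $[n-j]$. This is the deletion operation used in \cite{BL,BLM}.

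\subsection{Handle extensions preserve stability}

Let $E$ be stable with rate $F$, and let $(\rho,a,b)$ have a small defect $\delta>0$. Then $1/n\le\delta$, so $\rho^-$ has defect $O(\delta)$, with constants depending on $E'$. Correct $\rho^-$ to a solution and apply \eqref{eq:parity}. This gives an even solution within $\eta=F(O(\delta))+O(\delta)$ of $\rho$.

By \eqref{eq:correct}, $E'$ is stable, and it is polynomially stable if $E$ is. If $E$ is empty then $F=0$, and \eqref{eq:correct} is $O(\delta^{1/448})$. This proves Theorem \ref{thm:stable}.\qed

\subsection{If $E$ is testable then so is $E'$}

The proof of the next lemma changes the size of a solution by taking disjoint copies of a smaller one, as in \cite[Lemma 7.6]{BLT}.

\begin{lem}\label{lem:even}
Let $E$ be testable and let $\eta>0$. For all sufficiently large $n$, every solution of $E$ on $[n]$ is within $\eta$ of an even solution.
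\end{lem}

\begin{proof}
Take $W$ and $\delta$ from Fact \ref{fact:stat} for $\eps=\eta/2$. The possible $W$-statistics lie in a finite-dimensional simplex. So there is a finite list of solutions such that every solution $\rho$ has $W$-statistics within $\delta/2$ of those of a member of the list.

Fill $[n-j]$ with disjoint copies of that member and a bounded number of fixed points. The result is a solution whose $W$-statistics are within $\delta/2+O(1/n)$ of those of $\rho^-$, uniformly in $\rho$. For large $n$, Fact \ref{fact:stat} shows that $\rho^-$ is within $\eta/2$ of a solution. By \eqref{eq:parity}, $\rho$ is within $\eta/2+O(1/n)$ of an even solution.
\end{proof}

Given $\eps>0$, choose $\eta>0$ such that $2\eta+C((2|w|+1)\eta)^{1/448}<\eps$. If $n$ is too small for Lemma \ref{lem:even}, our tester reads the whole input. Otherwise it runs a tester for $E$ on $\rho$ with parameter $\eta$, and checks that $[a,b]x=w(\rho)x$ at $\lceil5/\eta\rceil$ independent random points $x$. It accepts if both tests pass.

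A solution is accepted with probability at least $0.99$. If $\rho$ is $\eta$-far, or if $\dH([a,b],w(\rho))\ge\eta$, the input is rejected with probability at least $0.99$. In the remaining case $\rho$ is within $2\eta$ of an even solution, so by \eqref{eq:correct} the input is not $\eps$-far. Hence $E'$ is testable.

\subsection{If $E'$ is testable then so is $E$}

We extend tuples by a random gluing along the cycles of $w$. Similar gluings are used to build sofic approximations of amalgams \cite{ES}.

For each $\ell\ge1$, use Fact \ref{fact:cycles} to fix $a_\ell,b_\ell\in\Sym(2\ell)$ with
\[
[a_\ell,b_\ell]=(1\ \dotsm\ \ell)(\ell+1\ \dotsm\ 2\ell).
\]
Given $\rho\in\Sym(n)^S$ and an integer $L\ge2$, define a random tuple $\rho^L=(\rho,a,b)$ as follows.
\begin{enumerate}
\item Mark each point independently with probability $1/L$.
\item Cut the cycles of $w(\rho)$ after every marked point, and cut each cycle without marks at one uniformly random place. Call the resulting arcs \emph{strings}.
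\item For each $\ell\le L^2$, arrange the strings of length $\ell$ in ordered pairs uniformly at random, leaving at most one unpaired.
\item On each such pair let $(a,b)$ be a copy of $(a_\ell,b_\ell)$. Let $a$ and $b$ fix all other points.
\end{enumerate}
Say that a sequence of tuples on sets of size tending to infinity \emph{converges} if its $W$-statistics converge for every finite $W$.

\begin{lem}\label{lem:extend}
The construction has the following properties.
\begin{enumerate}
\item If $L$ is large and $n$ is large in terms of $L$, then $\dH([a,b],w(\rho))\le4/L$ with probability at least $1/2$.
\item If $(\rho_i)$ converges and $L$ is fixed, then for every finite set $W$ of words in $S\sqcup\{\X,\Y\}$, the $W$-statistics of $\rho_i^L$ converge in probability to a constant. This constant depends only on $L$, $W$ and the limit of $(\rho_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
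We have $[a,b]x=w(\rho)x$ unless $x$ is marked or its string is unpaired. The string of $x$ is longer than $L^2$ with probability at most $2(1-1/L)^{\lfloor L^2/2\rfloor}$. The other unpaired strings contain at most $L^4$ points. So the expectation of $\dH([a,b],w(\rho))$ is at most $2/L$ for large $L$ and $n$, and (1) follows from Markov's inequality.

For (2), decorate the graph of $\rho_i$ with its strings of length at most $L^2$. The decoration near a point is determined by independent random choices within a bounded distance. By Chebyshev's inequality, the empirical distribution of decorated balls of any fixed radius therefore converges in probability, to a limit determined by $L$ and the limit of $(\rho_i)$.

Now evaluate the words of $W$ at a uniformly random point, revealing the pairing only when it is needed. This inspects a bounded number of decorated balls of bounded radius: one around the starting point, and one around the first point of each newly revealed partner string. A length whose limiting frequency is zero is encountered with probability $o(1)$. For any other length, the partner is uniform among linearly many unused strings. So with probability $1-o(1)$ the inspected balls are disjoint. Moreover, up to an error $o(1)$ in total variation, each new ball is an independent sample from the limiting distribution, conditioned on its center being the first point of a string of the required length.

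Hence the expected $W$-statistics converge to a limit that depends only on the stated data. The same exploration from two independent starting points gives asymptotically independent outcomes, so the variances tend to $0$.
\end{proof}

Suppose that $E'$ is testable and $E$ is not. By Fact \ref{fact:stat}, there is $\eps>0$ with the following property. For every $i$ there are a solution $\rho_i$ and an $\eps$-far tuple $\tau_i$, both on $[n_i]$, whose statistics for words of length at most $i$ differ by less than $1/i$. Since $\tau_i$ violates a relation somewhere, these statistics differ by at least $1/n_i$ for large $i$. Thus $n_i\to\infty$. After passing to a subsequence, $(\rho_i)$ and $(\tau_i)$ converge to the same limit.

We may assume that every $\rho_i$ is even. To arrange this, choose $i'=i'(i)\to\infty$ so slowly that $n_{i'}=o(n_i)$. Replace $\rho_i$ by an even number of copies of the original $\rho_{i'}$ and fewer than $2n_{i'}$ fixed points. This does not change the limit.

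Take $W$ and $\delta$ from Fact \ref{fact:stat} for $E'$ and $\eps$. Choose $L$ large, and then $i$ large. By Lemma \ref{lem:extend}, there are outcomes $\rho_i^L$ and $\tau_i^L$ whose $W$-statistics differ by less than $\delta/2$, and such that $\rho_i^L$ has defect at most $4/L$. By \eqref{eq:correct}, $\rho_i^L$ is within $C(4/L)^{1/448}$ of a solution of $E'$. For large $L$, the $W$-statistics of this solution differ from those of $\tau_i^L$ by less than $\delta$.

But $\tau_i^L$ is $\eps$-far for $E'$, because $\tau_i$ is $\eps$-far for $E$. This contradicts the choice of $W$ and $\delta$, and proves the equivalence in Theorem \ref{thm:main}. Its two numbered assertions now follow from \cite[Theorems 1 and 2]{BLM}.\qed

\end{document}
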